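\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Af}{\mathfrak A}
\newcommand{\wf}{\mathfrak w}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Wc}{\mathcal W}
\newcommand{\eps}{\epsilon}
\newcommand{\ad}{\operatorname{ad}}
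\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tree}{\operatorname{Tree}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\bal}{\boldsymbol\alpha}
\newcommand{\bt}{\mathbf t}

\begin{document}
\title{Many-body delocalization above the three-particle level spacing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider fermions with independent random orbital energies and a weak Gaussian two-body interaction. Altshuler, Gefen, Kamenev and Levitov predicted that, once the interaction exceeds the three-particle level spacing, a quasiparticle dissolves into many exact eigenstates under a Lorentzian envelope given by the golden rule. We prove this for typical eigenstates, at every positive temperature and uniformly in the volume. In the same limit, these eigenstates have Fermi--Dirac occupation numbers, and the occupation numbers lose their overlap with all conserved quantities. For the model without repeated indices, our condition on the interaction is sharp for the golden rule.
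\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Free fermions in a disordered sample never reach equilibrium, since the occupation number of each orbital is conserved. How strong must an interaction be to erase this memory?

In 1997 Altshuler, Gefen, Kamenev and Levitov \cite{AGKL} proposed a criterion. A particle decays into two particles and a hole, so the interaction matrix element should be compared with the level spacing of these three-particle states. When the matrix element is much larger than this spacing, the excitation should spread over many exact eigenstates, with a width given by Fermi's golden rule. The same comparison underlies the theory of the many-body localization transition \cite{GMP05,BAA}. Mathematical work on that transition has concentrated on the localized side.

In this paper we prove the delocalized side of the criterion for a random two-body model. The result covers both a quantum dot and a lattice of localized orbitals of arbitrary size.

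\subsection{Setup and the main result}
Let $\Lambda$ be a finite ordered set of orbitals, with fermion operators $c_j,c_j^*$, and put $n_j=c_j^*c_j$ and $\Nc=\sum_jn_j$. For $P=\{j<j'\}$ write $c_P=c_jc_{j'}$. An \emph{edge} is an ordered pair $\alpha=(P,Q)$ of two-element subsets of $\Lambda$. Its operator, reversal, support and charge are
\[O_\alpha=(c_P)^*c_Q,\qquad\bar\alpha=(Q,P),\qquad[\alpha]=P\cup Q,\qquad q_\alpha=\mathbf1_P-\mathbf1_Q.\]
The edge is \emph{proper} if $P\cap Q=\varnothing$. Given a set $\Ac$ of edges closed under reversal, and $V>0$, we study
\begin{equation}\label{ham}\tag{HAM}
H=H_0+W,\qquad H_0=\sum_{j\in\Lambda}\eps_jn_j,\qquad W=V\sum_{\alpha\in\Ac}J_\alpha O_\alpha.
\end{equation}
The energies $\eps_j$ are i.i.d.\ with a fixed compactly supported $C^2$ density $\rho$. The couplings are centered, jointly Gaussian and independent of the energies, with
\[J_{\bar\alpha}=\overline{J_\alpha},\qquad\E J_\alpha J_{\alpha'}=\mathbf1_{\alpha'=\bar\alpha}.\]

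We use three numbers $D,D_1,D_2\geq1$ attached to $\Ac$.
\begin{itemize}
\item Each orbital $j$ satisfies $j\in P$ for exactly $D$ proper edges $(P,Q)$.
\item Each orbital lies in at most $D_1$ improper edges, and any two distinct orbitals lie together in at most $D_1$ edges.
\item Each orbital lies in at most $D_2$ edges $(P,P)$, and each two-element set equals $P\triangle Q$ for at most $D_2$ edges.
\end{itemize}
The three-particle level spacing is of order $1/D$. The kinetic rate and the small parameter are
\begin{equation}\label{theta}
\Gamma=V^2D,\qquad\theta=\Gamma^{1/2}+\frac{D_1}{D}+\frac{D_2}{(VD)^2}.
\end{equation}
We consider sequences of models with $\theta\to0$, with no restriction on $|\Lambda|$. The main examples are as follows.
\begin{enumerate}
\item[(a)] \emph{Quantum dot.} Let $|\Lambda|=N$ and take all proper edges. Then $D\sim N^3/2$, $D_1=O(N^2)$ and $D_2=1$. The condition $\theta\to0$ reads $N^{-3}\ll V\ll N^{-3/2}$.
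\item[(b)] \emph{Quantum dot with repeated indices.} Take all edges. This is the two-body random interaction model, or mass-deformed complex SYK model. Now $D_2$ is of order $N$, and the condition reads $N^{-5/2}\ll V\ll N^{-3/2}$.
\item[(c)] \emph{Localized orbitals.} Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ and take all proper edges of diameter at most $R$. The condition reads $R^{-3d}\ll V\ll R^{-3d/2}$, for arbitrary $L\geq R$.
\end{enumerate}

Fix $\beta\geq0$ and $\mu\in\R$. Let $G$ be the density matrix proportional to $e^{-\beta H+\mu\Nc}$, and write $\av X=\tr(GX)$. Let $\av\cdot_0$ be the corresponding state for $W=0$, so that
\[\av{n_j}_0=f_j:=f(\eps_j),\qquad f(\eps)=(1+e^{\beta\eps-\mu})^{-1}.\]
Choose any measurable joint orthonormal eigenbasis $(\psi_a)$ of $H$ and $\Nc$. Denote the energies by $E_a$ and the Gibbs weights by $w_a=(\psi_a,G\psi_a)$.

\subsubsection{The golden rule}
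For energies $\eps_1,\eps_2,\eps_3$ put $g_+=f_1(1-f_2)(1-f_3)$ and $g_-=(1-f_1)f_2f_3$. Define
\begin{align}
\gamma(\eps)&=\int_0^\infty du\int_{\R^3}e^{iu(\eps+\eps_1-\eps_2-\eps_3)}(g_++g_-)\prod_{l=1}^3\rho(\eps_l)\,d\eps_l,\label{gamma}\\
\nu(\eps)=2\operatorname{Re}\gamma(\eps)&=2\pi\int_{\R^3}\boldsymbol\delta(\eps+\eps_1-\eps_2-\eps_3)(g_++g_-)\prod_{l=1}^3\rho(\eps_l)\,d\eps_l,\label{nu}
\end{align}
where $\boldsymbol\delta$ is the Dirac mass. The inner integral in \eqref{gamma} is $O((1+u^2)^{-3})$. If $\rho(\eps)>0$ then $\nu(\eps)>0$, as one sees by taking all $\eps_l$ close to $\eps$.

Let $S\subset\Lambda$ be a nonempty set of orbitals. A \emph{monomial} on $S$ is an ordered product
\[A=\prod_{j\in S}x_j,\qquad x_j\in\{1,\ c_j,\ c_j^*,\ n_j-f_j\}.\]
Its frequency $\Omega_A$ is defined by $[H_0,A]=\Omega_AA$. Its rate $\gamma_A$ is the sum of the rates of its factors, which in the four cases are respectively
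\begin{equation}\label{rates}
0,\qquad\gamma(\eps_j),\qquad\overline{\gamma(\eps_j)},\qquad\nu(\eps_j).
\end{equation}
Along the sequence of models, we keep fixed the size of $S$ and the types of the factors.

\subsubsection{The main result}
Write $A(t)=e^{itH}Ae^{-itH}$.

\begin{thm}\label{main}
Suppose $\theta\to0$. Let $A,B$ be monomials on $S$, let $\tau\geq0$ be arbitrary, and put $t=\tau/\Gamma$. Then
\begin{equation}\label{limit}
\E\sum_aw_a\Big|e^{-it\Omega_A}\big(\psi_a,A(t)B\psi_a\big)-e^{-\tau\gamma_A}\av{AB}_0\Big|^2\longrightarrow0.
\end{equation}
\end{thm}

The average over eigenstates and disorder stands outside the square. Thus \eqref{limit} describes individual eigenstates of individual samples.

\begin{cor}\label{cor}
Suppose $\theta\to0$, and let $B\neq1$ be a monomial.
\begin{enumerate}
\item \emph{Eigenstate thermalization.} We have $\E\sum_aw_a|(\psi_a,B\psi_a)|^2\to0$. Hence a typical eigenstate, restricted to $S$, approaches the Fermi--Dirac product state.
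\item \emph{Lorentzian line shape.} Let $m_a$ be the measure that puts the mass $|(\psi_{a'},B\psi_a)|^2$ at the point $(E_{a'}-E_a-\Omega_B)/\Gamma$, for each $a'$. Let
\[m(dx)=\frac{\av{B^*B}_0}{\pi}\,\frac{\operatorname{Re}\gamma_B}{(x+\operatorname{Im}\gamma_B)^2+(\operatorname{Re}\gamma_B)^2}\,dx.\]
Then $\E\sum_aw_a\sup_I|m_a(I)-m(I)|\to0$, where $I$ ranges over intervals. In particular
\begin{equation}\label{ipr}
\E\sum_aw_a\sum_{a'}|(\psi_{a'},B\psi_a)|^4\longrightarrow0.
\end{equation}
\item \emph{Loss of the local integrals of motion.} For $j\in S$ we have
\[\E\sup\big\{|\av{Z^*(n_j-f_j)}|^2:\ [H,Z]=0,\ \av{Z^*Z}\leq1\big\}\longrightarrow0.\]
\end{enumerate}
\end{cor}

When all edges are proper, the only lower bound on the interaction is $VD\to\infty$. The next theorem shows that it cannot be replaced by $VD\geq\kappa$, for any constant $\kappa$.

\begin{thm}\label{sharp}
Let $\beta=\mu=0$, and suppose that all edges are proper, $D_1/D\to0$ and $VD\to\kappa\in(0,\infty)$. Let $A=n_j-\frac12$. For every sufficiently small $\tau>0$, and any functions $z$ of the energies alone,
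\[\liminf\E\big|\av{A(\tau/\Gamma)A}-z\big|>0.\]
In particular \eqref{limit} fails.
\end{thm}

\begin{rem}
With $B=c_j^*$, part (2) of Corollary \ref{cor} is the prediction of \cite{AGKL} in its positive temperature form \cite{GMP16,KS}. To compare units, consider a dot with level spacing $\Delta$, conductance $g$ and temperature $T$. It has $N\approx T/\Delta$ active orbitals and $V\approx1/(Ng)$, so $VN^3\gg1$ means $T\gg\Delta\sqrt g$. With $B=c_j^*c_{j'}$, the inner sum in \eqref{ipr} is the inverse participation ratio by which \cite[(17b)--(17c)]{BAA} distinguishes insulators from metals.
\end{rem}

\begin{rem}\label{scope}
The results are limits as $\theta\to0$, and concern eigenstates that are typical for the Gibbs weights. At fixed $\theta$, the quantities in Corollary \ref{cor} are shown to be small uniformly in the volume, but not to vanish. We prove nothing about dc conductivity or zero temperature. Theorem \ref{sharp} concerns the golden rule and does not assert localization. Finally, our levels are independent and the variance of our couplings does not depend on energy, whereas \cite{BAA} restricts the energy transfer.
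\end{rem}

\subsection{Background and history}
The argument of \cite{AGKL} replaces Fock space by a Cayley tree. It was extended to localized orbitals in \cite{GMP05,BAA} and revisited for dots in \cite{GMP16}. Like examples (a) and (c), the analysis in \cite{GMP05,BAA,GMP16} keeps only matrix elements with four distinct indices. Gornyi, Mirlin, Polyakov and Burin \cite{GMPB} later argued that the remaining elements cause spectral diffusion, which lowers the delocalization threshold by a power. Kozii and Skvortsov \cite{KS} computed the fluctuations of the decay rate diagrammatically, and found that they become large at the scale in Theorem \ref{sharp}. Fermi--Dirac occupation numbers in eigenstates of the two-body model were studied theoretically and numerically by Flambaum and Izrailev \cite{FI}. None of these works is mathematically rigorous.

For rigorous results on the localized side we refer to \cite{Im,EK} and the notes \cite{Hu}. On the other side, eigenstate thermalization has been proved for Wigner matrices \cite{CES} and for Rosenzweig--Porter type models \cite{CEH}, which do not have a two-body structure. The weak form that holds for translation invariant systems \cite{BKL} relies on averaging over translations, and also holds without interaction. Eigenvectors of the SYK model, which has no one-body term, are studied in \cite{BC,He}.

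The closest dynamical result is that of Madsen, Nam, Spohn and Tran \cite{MNST}, which builds on Lukkarinen and Spohn \cite{LS}. It gives golden rule decay of the thermal two-point function of a translation invariant lattice Fermi gas, for $d\geq4$ and short kinetic times. To our knowledge, Theorem \ref{main} is the first proof of the golden rule in individual eigenstates of a weakly interacting disordered Fermi system, and Corollary \ref{cor} is the first proof of delocalization in the regime of \cite{AGKL}.

\subsection{The difficulty}
Three obstacles arise. First, the Dyson series can be summed only for small $\tau$. Information about eigenstates requires correlations that have already decayed, so we need arbitrarily large $\tau$.

Second, the direct bound on the remainder of this series loses a factor $\Gamma^{-1/2}$. Expanding to order $\log(1/\Gamma)$ would absorb the loss, but would require $VD$ to exceed a power of this logarithm. We assume only $VD\to\infty$.

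Third, the Gibbs state depends on the couplings. The sum of the norms of the interaction terms at one orbital is of order $VD$, which is large, so the standard high temperature expansion does not apply.

\subsection{The strategy}\label{strategy}
\emph{Idea 1: Restarting the expansion.} We cut time into finitely many short kinetic intervals. On each one we expand the output of the previous intervals, which retains all earlier collisions. A contraction between two different intervals turns out to be negligible. This cancellation, and the use of widely separated truncation orders on successive intervals, are due to Deng and Hani \cite{DH} in wave turbulence. Errors are propagated by stationarity of the Gibbs state, as in \cite{LS}.

\emph{Idea 2: Nested windows.} In the remainder, each further collision is confined to a window half as long as the previous one. After $r$ steps this gains $2^{-r^2/4}$, which beats every factorial loss. This is a dyadic form of the partial time integration of Erd\H{o}s and Yau \cite{EY}. It allows all truncation orders to stay bounded as $\theta\to0$.

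\emph{Idea 3: Differentiating the Gibbs state.} We integrate by parts in the couplings and energies against the true Gibbs state. Its derivatives are bounded uniformly in the volume, and each derivative in a coupling gains $\Gamma^{1/2}$. The leading terms are trees. Their count is similar to those used for SYK models in \cite{CL,GPSZ}, and their time integrals are of the kind treated by Davies \cite{Da}.

\emph{Idea 4: From long times to eigenstates.} A time average does not change diagonal matrix elements. As in Mazur's argument \cite{Ma}, their variance is therefore bounded by an autocorrelation at finite times. We apply this to the operator $A(t)B$, which calls for a four-time correlation function.

\subsection{Future horizons}
Two problems seem the most natural. One is to treat example (b) below $V=N^{-5/2}$, where the spectral diffusion of \cite{GMPB} dephases an orbital faster than it decays. The other is to show, in example (c), that the quantity in Corollary \ref{cor}(3) tends to zero as $L\to\infty$ at fixed $R$ and $V$.

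\section{Description of main ideas}
\subsection{An example}
This subsection is heuristic and is not used in the proof. Let $\Omega_\alpha=\sum_jq_\alpha(j)\eps_j$. After the couplings are averaged, the second Dyson term of $c_j$ is
\[-V^2\sum_\alpha\int_{0<t_1<t_2<t}e^{i(t_2-t_1)\Omega_\alpha}[O_\alpha^*,[O_\alpha,c_j]]\,dt_1dt_2.\]
A proper edge brings three new random energies. Averaging them confines $t_2-t_1$ to size $O(1)$, and the result is $-\Gamma t\,\gamma(\eps_j)c_j$. If $t_1$ and $t_2$ are required to lie in two consecutive intervals, both must be near the common endpoint, and the contribution is only $O(\Gamma)$.

At higher order, an edge may bring no new energy into its phase. It may repeat an earlier edge, or have $O_\alpha=n_jn_{j'}$. Both of its time integrals are then free. There are $O(D_2)$ such edges, so they contribute $D_2V^2t^2=\tau^2D_2/(VD)^2$. This explains the last term of $\theta$.

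\subsection{Structure of the paper}
Section \ref{prep} states four estimates and deduces Theorem \ref{main} and Corollary \ref{cor} from them. The estimates are proved in Sections \ref{secred}--\ref{secright}, and Theorem \ref{sharp} is proved in Section \ref{secsharp}. Appendix \ref{app} contains two lemmas on Gibbs states. No result of the cited papers is needed.

\section{Preparations for the proof}\label{prep}
\subsection{Norms, parameters, and notations}
We identify $S$ with a fixed ordered set and \emph{freeze} the energies $\eps_j$, $j\in S$, at values where $\rho>0$. The symbol $\E$ averages over all the remaining randomness, and $\E_J$ over the couplings alone. The quantities in Theorem \ref{main} and Corollary \ref{cor} are bounded, so by dominated convergence it suffices to prove them with frozen energies.

We always assume that $\theta$ is bounded. Constants $C,C_0$ depend on this bound and on $\rho,\beta,\mu,|S|$, but not on the frozen energies. Further dependence is indicated. Note that each orbital lies in at most $CD$ edges.

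Let $\Af_Y$ be the algebra generated by $c_j,c_j^*$ for $j\in Y$. We write $\|\cdot\|$ for the operator norm, and $\|\cdot\|_1$, $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms. Monomials have norm at most $1$ and form a basis of $\Af_S$. The adjoint of a monomial is a monomial up to a sign.

Let $\Uc_tX=e^{itH}Xe^{-itH}$, and let $\Uc_t^0$ be the same map for $H_0$. On $\Af_S$ define
\[\Lc A=-\gamma_AA\quad\text{for monomials }A,\qquad\Tc_t=\Uc_t^0e^{\Gamma t\Lc}.\]
The maps $\Lc$ and $\Uc^0_t$ commute, and both commute with taking adjoints. For a random operator $X$, put
\[\|X\|_{(t)}=\big(\E\av{(\Uc_t^0X)^*\,\Uc_t^0X}\big)^{1/2}=\big(\E\|(\Uc_t^0X)G^{1/2}\|_2^2\big)^{1/2}.\]

\subsection{The Duhamel expansion}
Define
\[\Sc(t,t')=\Uc^0_{-t}\Uc_{t-t'}\Uc^0_{t'},\qquad\Wc(t)=iV\sum_{\alpha\in\Ac}J_\alpha e^{-it\Omega_\alpha}\ad O_\alpha,\]
where $(\ad O)X=[O,X]$ and $\Omega_\alpha=\sum_jq_\alpha(j)\eps_j$. Differentiation in $t'$ and invariance of $G$ under $\Uc_t$ give
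\begin{equation}\label{duh}
\Sc(t,t')=1+\int_{t'}^t\Sc(t,s)\Wc(s)\,ds,\qquad\|\Sc(t,t')X\|_{(t)}=\|X\|_{(t')}.
\end{equation}
For an interval $I$, let $\Dc_0(I)=1$, and let $\Dc_n(I)$ be the integral of $\Wc(t_n)\cdots\Wc(t_1)$ over $t_1<\dots<t_n$ in $I$.

\subsection{Combinatorial structures}
For a family $\bal=(\alpha_1,\dots,\alpha_m)$ of edges, put $Y(\bal)=S\cup\bigcup_v[\alpha_v]$. The family is \emph{connected} if it can be ordered so that each edge meets the union of $S$ and the preceding supports. A connected family of $k$ proper edges with $|Y|=|S|+3k$ is a \emph{tree}.

\begin{df}\label{defexpr}
An \emph{expression} of order $m\geq0$ and size $M$ is a random operator
\begin{equation}\label{expr}
X=V^m\int_{I_1\times\dots\times I_m}\sum_{\bal\in\Ac^m}\Big(\prod_{v=1}^mJ_{\alpha_v}e^{-it_v\Omega_{\alpha_v}}\Big)K(\bt,\bal)\,d\bt.
\end{equation}
Here the \emph{windows} $I_v$ are intervals of lengths $\ell_v\leq1/\Gamma$. The kernel $K$ is measurable, is not random (it may depend on the frozen energies), and satisfies:
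\begin{enumerate}
\item[(i)] $K(\bt,\bal)\in\Af_{Y(\bal)}$ and $\|K(\bt,\bal)\|\leq M$;
\item[(ii)] $K(\bt,\bal)=0$ unless $\bal$ is connected;
\item[(iii)] $[n_j,K]=\big(q(j)+\sum_vq_{\alpha_v}(j)\big)K$ for all $j$, with a fixed $q$ supported in $S$.
\end{enumerate}
Its \emph{weight} is $\wf(X)=M\prod_v(\Gamma\ell_v)^{1/2}$. Order, size and weight always refer to a given representation.
\end{df}

Monomials are expressions of order zero. Adjoints and products of expressions are expressions; in a product the orders add and the weights multiply. By (iii), $\Uc_t^0X$ is an expression with the windows shifted by $-t$ and the same weight. Applying $\Wc(s)$ and integrating $s$ over a window raises the order by one and at most doubles the size. Property (ii) survives this operation because the even operator $O_\alpha$ commutes with $\Af_Y$ when $[\alpha]\cap Y=\varnothing$. Time ordering can be included in $K$.

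For $m=2k$ define
\begin{equation}\label{tree}
\Tree(X)=V^m\sum_\Pi\sum_{\bal}\int_{I_1\times\dots\times I_m}\E\Big[\av{K(\bt,\bal)}_0\prod_ve^{-it_v\Omega_{\alpha_v}}\Big]d\bt.
\end{equation}
Here $\Pi$ ranges over the pairings of $\{1,\dots,m\}$. The second sum is restricted to $\alpha_{v'}=\bar\alpha_v$ for each pair $\{v<v'\}\in\Pi$, and the $k$ edges $\alpha_v$ must form a tree. For odd $m$ put $\Tree(X)=0$. Invariance of $\av\cdot_0$ gives $\Tree(\Uc_t^0X)=\Tree(X)$.

\subsection{The main estimates}
\begin{prop}\label{red}
Every expression $X$ of order $m$ satisfies
\[|\Tree(X)|\leq C^{m+1}m!\,\wf(X),\qquad|\E\av X-\Tree(X)|\leq\theta\,(m+2)^{C(m+1)}\wf(X).\]
\end{prop}
Applying this to $\Uc_t^0(X^*X)$ and using $(2m)!\leq4^m(m!)^2$, we get for every $t$
\begin{equation}\label{norm}
\|X\|_{(t)}\leq\big(C^{m+1}m!+\theta^{1/2}(m+2)^{C(m+1)}\big)\wf(X).
\end{equation}

\begin{prop}\label{remainder}
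Let $I=[t',t]$ with $\delta:=\Gamma|I|\leq1$, and let $X$ be an expression of order $m_0$ and size $M$. For every $n\geq1$,
\[\Big\|\Big(\Sc(t,t')-\sum_{k<n}\Dc_k(I)\Big)X\Big\|_{(t)}\leq M\delta^{n/2}\big(C(m_0)\,C_0^n+C(m_0,n)\,\theta^{1/2}\big).\]
The constant $C_0$ is independent of $m_0$ and $n$.
\end{prop}

Below, each $\Mc_r$ denotes left or right multiplication by a fixed monomial $B_r$ on $S$.

\begin{prop}\label{asym}
Suppose $\theta\to0$. Let $I_1,\dots,I_p$ be consecutive intervals with fixed $\delta_r=\Gamma|I_r|\leq1$, and let $A$ be a monomial. For fixed $m_1,\dots,m_p$ put
\[X=\Mc_p\Dc_{m_p}(I_p)\cdots\Mc_1\Dc_{m_1}(I_1)A.\]
If some $m_r$ is odd, then $\Tree(X)\to0$. If $m_r=2k_r$ for all $r$, then
\[\Tree(X)\longrightarrow\Big\langle\Mc_p\frac{(\delta_p\Lc)^{k_p}}{k_p!}\cdots\Mc_1\frac{(\delta_1\Lc)^{k_1}}{k_1!}A\Big\rangle_0.\]
\end{prop}

\begin{prop}\label{right}
Let $B$ be a monomial, $Z$ a random operator with $\|Z\|\leq1$, and $X$ a finite sum of expressions. Then
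\[\|(Z-X)B\|_{(t)}\leq C\|Z-X\|_{(t)}+C_X\Gamma^{1/4},\]
where $C_X$ depends on $X$ only through the number, orders and sizes of the summands.
\end{prop}

\subsection{The inductive scheme}
We now combine the four estimates into a limit for correlations at several times.

\begin{prop}\label{regression}
Suppose $\theta\to0$. Let $A$ be a monomial, fix $\delta_1,\dots,\delta_p\geq0$, and put $T_r=\delta_r/\Gamma$. Then
\[\E\av{\Mc_p\Uc_{T_p}\cdots\Mc_1\Uc_{T_1}A}-\av{\Mc_p\Tc_{T_p}\cdots\Mc_1\Tc_{T_1}A}_0\longrightarrow0.\]
\end{prop}
\begin{proof}
By inserting multiplications by $1$, we may assume $\delta_r\leq\min(1,(2C_0)^{-2})$. Let $t_r=T_1+\dots+T_r$ and $I_r=[t_{r-1},t_r]$, with $t_0=0$. Define
\[Z_0=A,\qquad Z_r=\Mc_r\Sc(t_r,t_{r-1})Z_{r-1},\]
so that $\|Z_r\|\leq1$. We move all free evolutions to the left, using $\Mc_r\Uc_t^0=e^{-it\Omega_{B_r}}\Uc_t^0\Mc_r$. Both terms in the proposition acquire the same nonrandom phase. It remains to show that
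\begin{equation}\label{goal}
\E\av{\Uc^0_{t_p}Z_p}\longrightarrow\av{\Mc_pe^{\delta_p\Lc}\cdots\Mc_1e^{\delta_1\Lc}A}_0.
\end{equation}

For integers $n_1,\dots,n_p\geq1$, independent of the model, define
\[X_0=A,\qquad X_r=\Mc_r\sum_{k<n_r}\Dc_k(I_r)X_{r-1},\qquad d_r=\limsup\|Z_r-X_r\|_{(t_r)}.\]
Each $X_r$ is a sum of expressions whose number, orders and sizes depend only on $n_1,\dots,n_r$. Left multiplication by a monomial does not increase $\|\cdot\|_{(t)}$, and right multiplication is controlled by Proposition \ref{right}. Hence \eqref{duh} and Proposition \ref{remainder} give $d_0=0$ and
\[d_r\leq Cd_{r-1}+C(n_1,\dots,n_{r-1})\,2^{-n_r}.\]
Choosing $n_1$ large, then $n_2$ large, and so on, we make $d_p$ as small as we wish. Note that $|\E\av{\Uc^0_{t_p}(Z_p-X_p)}|\leq\|Z_p-X_p\|_{(t_p)}$.

By Propositions \ref{red} and \ref{asym}, $\E\av{\Uc^0_{t_p}X_p}$ converges to the right side of \eqref{goal} with each exponential replaced by $\sum_{2k<n_r}(\delta_r\Lc)^k/k!$. Since $\Lc$ is a fixed matrix on $\Af_S$, this replacement has an arbitrarily small effect once all $n_r$ are large. This proves \eqref{goal}.
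\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}
\begin{proof}[Proof of Theorem \ref{main}]
Put $X=\Uc_t(A)B$ and $z=\av{\Tc_t(A)B}_0$. We must show that $\E\sum_aw_a|(\psi_a,(X-z)\psi_a)|^2\to0$. Proposition \ref{regression} gives $\E\av X=z+o(1)$. For $s=\sigma/\Gamma$ with fixed $\sigma\geq\tau$, we have the identity
\[X^*\,\Uc_sX=B^*\,\Uc_t\big(A^*\,\Uc_{s-t}(\Uc_t(A)B)\big).\]
Proposition \ref{regression} applies to the right side and replaces each $\Uc$ by $\Tc$.

Let $\nu_*=\min_{j\in S}\nu(\eps_j)>0$. Every monomial other than $1$ has mean zero in $\av\cdot_0$ and satisfies $\operatorname{Re}\gamma_A\geq\nu_*/2$. Therefore
\[\big\|\Tc_{s-t}(\Tc_t(A)B)-z\big\|\leq Ce^{-\nu_*(\sigma-\tau)/2}.\]
Since $\av{B^*\Tc_t(A^*)}_0=\bar z$, it follows that
\begin{equation}\label{decay}
\limsup\big|\E\av{(X-z)^*\,\Uc_s(X-z)}\big|\leq Ce^{-\nu_*(\sigma-\tau)/2}.
\end{equation}

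Fix an integer $L$ and put $\bar X=L^{-1}\sum_{l=1}^L\Uc_{ls}(X-z)$. This operator has the same diagonal matrix elements as $X-z$. Hence
\[\sum_aw_a|(\psi_a,(X-z)\psi_a)|^2\leq\av{\bar X^*\bar X}=\frac1{L^2}\sum_{l,l'}\av{(X-z)^*\,\Uc_{(l'-l)s}(X-z)}.\]
The terms with $l=l'$ contribute at most $4/L$. The terms with $l'>l$ are controlled by \eqref{decay}, and the others are their complex conjugates. The upper limit of the expectation is thus at most $4/L+Ce^{-\nu_*(\sigma-\tau)/2}$. Let $L\to\infty$ and $\sigma\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) is \eqref{limit} with $A=1$. For (2), put $t=\tau/\Gamma$ and note that
\[\int e^{-i\tau x}\,m_a(dx)=e^{it\Omega_B}(\psi_a,B^*(t)B\psi_a).\]
Sample $a$ with the weights $w_a$. By \eqref{limit} with $A=B^*$, the right side converges in probability to $e^{-\tau\overline{\gamma_B}}\av{B^*B}_0$ for each $\tau\geq0$. This is the Fourier transform of $m$. Negative $\tau$ follow by conjugation.

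By dominated convergence in $\tau$, we get $\int\phi\,dm_a\to\int\phi\,dm$ in probability for every Schwartz function $\phi$. The total masses also converge. Since $m$ has no atoms, approximation of indicator functions gives $m_a(I)\to m(I)$ for each interval $I$. A finite partition of $\R$ into intervals of small $m$-measure makes this uniform in $I$. In particular the largest atom of $m_a$ tends to zero. It bounds the inner sum in \eqref{ipr}, because $m_a(\R)\leq1$.

For (3), take $B=n_j-f_j$. The operator $Z$ has matrix elements only between states of equal energy. Cauchy--Schwarz then gives $|\av{Z^*B}|^2\leq\sum_aw_am_a(\{0\})$, and (2) applies.
\end{proof}

\section{Reduction to trees}\label{secred}
In this section we prove Proposition \ref{red}. The case $m=0$ follows from Lemma \ref{decouple}, so assume $m\geq1$. Put $y=|S|+4m$.

\emph{Step 1: Averaging the couplings.} Write $\partial_\alpha$ for the derivative in $J_\alpha$, as in Appendix \ref{app}. Repeated use of $\E_J[J_\alpha F]=\E_J[\partial_{\bar\alpha}F]$ gives
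\begin{equation}\label{ibp}
\E_J\Big[\av K\prod_vJ_{\alpha_v}\Big]=\sum_\Pi\Big(\prod_{\{v<v'\}\in\Pi}\mathbf1_{\alpha_{v'}=\bar\alpha_v}\Big)F_\Pi,\qquad F_\Pi=\E_J\Big[\Big(\prod_{\{v\}\in\Pi}\partial_{\bar\alpha_v}\Big)\av K\Big].
\end{equation}
Here $\Pi$ ranges over the partitions of $\{1,\dots,m\}$ into pairs and singletons, which we call \emph{blocks}. Fix $\Pi$, with $k$ blocks. A block $b=\{v<v'\}$ or $b=\{v\}$ carries the edge $\alpha_b=\alpha_v$ and the time $u_b=t_v-t_{v'}$ or $u_b=t_v$, respectively. The phase in \eqref{expr} becomes
\[\prod_je^{-is_j\eps_j},\qquad s_j=\sum_bq_{\alpha_b}(j)\,u_b.\]
By Lemma \ref{deriv}, each singleton contributes an extra factor $V$ through $F_\Pi$. So every block carries $V^2$ in total.

\emph{Step 2: Ordering the blocks.} By (ii) we may assume that the family $(\alpha_b)$ is connected. We order it by a breadth-first search. Start with the ordered list $S$. At each step, find the earliest listed orbital that lies in an unused edge, and call it the \emph{parent}. Take the unused block of smallest label whose edge contains the parent, and append the new orbitals of this edge to the list, in the order of $\Lambda$. The positions of the successive parents are nondecreasing.

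Number the blocks $b=1,\dots,k$ in this order, and let $Y_b$ be the set of orbitals listed after step $b$. Call $\alpha_b$
\begin{itemize}
\item \emph{branching}, if it is proper and meets $Y_{b-1}$ in exactly one orbital;
\item \emph{closed}, if $q_{\alpha_b}$ is supported in $Y_{b-1}$;
\item \emph{open}, otherwise.
\end{itemize}
The family is a tree exactly when all its edges are branching. Given the earlier edges, there are at most $2Dy$ branching choices for $\alpha_b$. An open edge is improper or contains two listed orbitals, so there are at most $2D_1y^2$ open choices. There are at most $y^4+D_2y^2+D_2y\leq3D_2y^4$ closed choices, according to whether $|P\cap Q|$ is $0$, $1$ or $2$.

\emph{Step 3: Averaging the energies.} For each edge $\alpha_b$ that is not closed, choose a \emph{pivot} $j_b\notin Y_{b-1}$ with $q_{\alpha_b}(j_b)\neq0$. The pivots are distinct and lie outside $S$. For a smooth function $F$ of the energies, let $\|F\|_*$ be the supremum of all its derivatives of order at most two in each pivot energy, including order zero. Integrating by parts with $1-\partial_{\eps_{j_b}}^2$ in each pivot gives
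\begin{equation}\label{pivot}
\Big|\E\Big[F\prod_je^{-is_j\eps_j}\Big]\Big|\leq C^k\|F\|_*\prod_{b\text{ not closed}}(1+s_{j_b}^2)^{-1}.
\end{equation}
If $\Pi$ has $k_1$ singletons, Lemma \ref{deriv} gives
\begin{equation}\label{crude}
\|F_\Pi\|_*\leq V^{k_1}(m+2)^{Cm}M.
\end{equation}
If $k_1=0$, we also have
\begin{equation}\label{fine}
\|F_\Pi-\av K_0\|_*\leq\Gamma(m+2)^{Cm}M,\qquad\|\av K_0\|_*\leq C^kM.
\end{equation}
The first bound is Lemma \ref{decouple}. For the second, note that $\av K_0$ is affine in each $f_j$ and is bounded by $M$ for all values $f_j\in[0,1]$. A derivative in $f_j$ therefore at most doubles the bound, and $f',f''$ are bounded.

\emph{Step 4: The time integrals.} The pivot $j_b$ lies in no earlier edge. Hence
\begin{equation}\label{triang}
s_{j_b}=\pm u_b+(\text{a combination of the }u_{b'},\ b'>b).
\end{equation}
We integrate the product in \eqref{pivot} over the times of block $1$, then block $2$, and so on. At step $b$, the only remaining factor that can depend on $u_b$ is that of $j_b$. Put $\omega_b=\prod_{v\in b}(\Gamma\ell_v)^{1/2}$, and recall that $\Gamma\ell_v\leq1$. The integral for block $b$ is at most
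\begin{align*}
\pi\min(\ell_v,\ell_{v'})&\leq\pi\Gamma^{-1}\omega_b&&\text{for a pair with a pivot},\\
\ell_v\ell_{v'}&\leq\Gamma^{-2}\omega_b&&\text{for a closed pair},\\
\min(\pi,\ell_v)&\leq2\Gamma^{-1/2}\omega_b&&\text{for a singleton with a pivot},\\
\ell_v&\leq\Gamma^{-1}\omega_b&&\text{for a closed singleton}.
\end{align*}
Multiply by $V^2$ and by the number of choices from Step 2. The total cost of a block is then at most $Cy^4\omega_b$ times the entry of this table:
\[\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccc}
&\text{branching}&\text{open}&\text{closed}\\\hline
\text{pair}&1&D_1/D&D_2/(VD)^2\\
\text{singleton}&\Gamma^{1/2}&\Gamma^{1/2}D_1/D&\Gamma D_2/(VD)^2
\end{array}\]
Every entry other than the first is at most $C\theta$.

\emph{Step 5: Summation.} There are at most $m^m$ partitions, $m!$ orders of the blocks, and $3^m$ assignments of types. By \eqref{crude} and the table, the terms in which some block is not a branching pair contribute at most $\theta(m+2)^{C(m+1)}\wf(X)$. In the other terms, we may replace $F_\Pi$ by $\av K_0$ at the same cost, by \eqref{fine}. What remains is $\Tree(X)$. This proves the second estimate.

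For the first estimate we count trees more carefully. Let $m=2k$ and fix one of the $m!/(2^kk!)$ pairings. A tree is determined by the order of its blocks, the positions of the parents, and the edge taken at each parent. There are $k!$ orders. The positions form a nondecreasing sequence of length $k$ in $\{1,\dots,|S|+3k\}$, which leaves at most $2^{|S|+4k}$ choices. Each edge has at most $2D$ choices. So the number of trees is at most
\begin{equation}\label{count}
k!\,2^{|S|+4k}(2D)^k.
\end{equation}
By \eqref{pivot}, \eqref{fine} and Step 4, each tree contributes at most $(CV^2/\Gamma)^k\wf(X)$. Since $V^2D=\Gamma$, we obtain $|\Tree(X)|\leq C^{m+1}m!\,\wf(X)$.\qed

\section{The remainder: nested windows}\label{secrem}
In this section we prove Proposition \ref{remainder}. Let $\Delta$ be a dyadic subinterval of $I=[t',t]$ of length $2^{-r}|I|$, with right endpoint $\Delta^+$. Let $I=\Delta_0\supset\dots\supset\Delta_r=\Delta$ be its ancestors, and put
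\[\Sigma_\Delta=\{t'<t_1<\dots<t_{n+r}:\ t_{n+l}\in\Delta_l\text{ for }0\leq l\leq r\}.\]
Define
\[\Qc_\Delta=\int_{\Sigma_\Delta}\Wc(t_{n+r})\cdots\Wc(t_1)\,d\bt,\qquad\Rc_\Delta=\int_{\Sigma_\Delta}\Sc(\Delta^+,t_{n+r})\Wc(t_{n+r})\cdots\Wc(t_1)\,d\bt.\]
Iteration of \eqref{duh} shows that $\Sc(t,t')-\sum_{k<n}\Dc_k(I)=\Rc_I$.

Apply \eqref{duh} once more to $\Sc(\Delta^+,t_{n+r})$. The new time lies in one of the two halves $\Delta'$ of $\Delta$, so
\[\Rc_\Delta=\Qc_\Delta+\sum_{\Delta'}\Sc(\Delta^+,\Delta'^+)\Rc_{\Delta'}.\]
Fix a realization of the disorder. As maps on operators with the operator norm, the $\Rc_\Delta$ of generation $r$ have total norm at most $2^r(2\|W\||I|)^{n+r}2^{-r(r+1)/2}$. This tends to zero as $r\to\infty$. Consequently
\begin{equation}\label{dyadic}
\Rc_I=\sum_\Delta\Sc(t,\Delta^+)\Qc_\Delta,\qquad\|\Rc_IX\|_{(t)}\leq\sum_\Delta\|\Qc_\Delta X\|_{(\Delta^+)},
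\end{equation}
where the sums run over all dyadic subintervals of $I$, and we used \eqref{duh} and Fatou's lemma.

Now $\Qc_\Delta X$ is an expression of order $m=m_0+n+r$ and size $2^{n+r}M$. Its new windows are $n$ copies of $I$, followed by $\Delta_1,\dots,\Delta_r$. Average its kernel over the simultaneous permutations of the $n$ variables $(t_v,\alpha_v)$ belonging to these copies of $I$. This does not change the operator. The kernel is supported on ordered times, so at each point at most one of the $n!$ permuted kernels is nonzero. The size is therefore divided by $n!$, and
\[\wf(\Qc_\Delta X)\leq\frac{2^{n+r}M}{n!}\,\delta^{n/2}\,2^{-r(r+1)/4}.\]
Insert this in \eqref{norm}, use $m!\leq3^mm_0!\,n!\,r!$, and recall that there are $2^r$ intervals of generation $r$. We get
\[\|\Rc_IX\|_{(t)}\leq M\delta^{n/2}\sum_{r\geq0}2^{n+2r-r(r+1)/4}\Big(C(3C)^mm_0!\,r!+\theta^{1/2}(m+2)^{C(m+1)}\Big).\]
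Both series converge, because their terms are bounded by $e^{O(r\log r)}2^{-r^2/4}$ for large $r$. The first is at most $C(m_0)(6C)^n$, and the second is at most $C(m_0,n)\theta^{1/2}$. This proves the proposition with $C_0=6C$.\qed

\section{Asymptotics of the tree terms}\label{secasym}
In this section we prove Proposition \ref{asym}. We may assume that $\sum_rm_r=2k$ is even and positive. Constants may now depend on $k$.

\subsection{Only immediate pairings survive}
Label the times in increasing order. The kernel of $X$ is the indicator function of this ordering, times an operator $K(\bal)$ that does not depend on the times.

Fix a pairing. For each pair $b=\{v<v'\}$, we now use the variables $u_b=t_{v'}-t_v>0$ and $\sigma_b=\Gamma t_v$. The contribution of the pairing to \eqref{tree} is
\begin{equation}\label{slow}
D^{-k}\sum_{\text{trees}}\int_{\R_+^k}\operatorname{vol}_\Gamma(u)\ \E\Big[\av{K(\bal)}_0\prod_be^{iu_b\Omega_{\alpha_b}}\Big]du.
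\end{equation}
Here $\operatorname{vol}_\Gamma(u)\leq1$ is the measure of the set of $\sigma$ for which the times are ordered and lie in the correct intervals.

By \eqref{pivot} and \eqref{fine}, the expectation is at most $C\prod_b(1+s_{j_b}^2)^{-1}$. By \eqref{triang}, the map $u\mapsto(s_{j_b})$ is invertible, and its matrix has entries in $\{0,\pm1\}$. There are finitely many such matrices. So the expectation is bounded by a single function $h\in L^1(\R^k)$, for all trees and all models. There are at most $CD^k$ trees, by \eqref{count}. By dominated convergence, we may replace $\operatorname{vol}_\Gamma(u)$ by its limit as $\Gamma\to0$, with an error $o(1)$.

If a third index, belonging to a pair $b'$, lies between the indices of $b$, then $|\sigma_b-\sigma_{b'}|\leq\Gamma(u_b+u_{b'})$. If the two times of $b$ lie in different intervals, then $\sigma_b$ is within $\Gamma u_b$ of a rescaled endpoint. In both cases $\operatorname{vol}_\Gamma(u)\to0$.

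The only other possibility is that $m_r=2k_r$ for all $r$ and the pairing is $\{1,2\},\{3,4\},\dots$. Then $\operatorname{vol}_\Gamma(u)\to\prod_r\delta_r^{k_r}/k_r!$. The $b$-th pair acts through the map
\[\Cc_{\alpha_b}(u_b),\qquad\text{where}\quad\Cc_\alpha(u)=-e^{iu\Omega_\alpha}\ad O_\alpha^*\,\ad O_\alpha.\]
It remains to evaluate \eqref{slow} for this pairing, without the factor $\operatorname{vol}_\Gamma$. Call this quantity $\mathcal I$.

\subsection{A single collision}
Use the basis of monomials on all of $\Lambda$. Let $\Pc$ be the projection onto $\Af_S$ that kills each monomial with a nontrivial factor outside $S$. Then $\av{\Pc\,\cdot}_0=\av\cdot_0$, and $\Pc$ commutes with every $\Mc_r$. Let $\Lc_j$ multiply a monomial by minus the rate \eqref{rates} of its $j$-th factor. Then
\begin{equation}\label{PL}
\Pc\Lc_j=0\quad(j\notin S),\qquad\Pc\Lc_j=\Lc_j\Pc\quad(j\in S),\qquad\Lc=\sum_{j\in S}\Lc_j\ \text{ on }\Af_S.
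\end{equation}

\begin{lem}\label{collision}
Let $Y\supset S$, and let $\alpha=(P,Q)$ be proper with $[\alpha]\cap Y=\{j\}$ and $j\in P$. Let $\E'$ average over the three other energies of $\alpha$. For $Z\in\Af_Y$ independent of these energies,
\[\int_0^\infty\E'\,\Pc\big(\Cc_\alpha(u)+\Cc_{\bar\alpha}(u)\big)Z\,du=\Pc\Lc_jZ,\]
and the integrand is $O((1+u^2)^{-3})$.
\end{lem}
\begin{proof}
It suffices to treat a monomial $Z$. The factors of $Z$ away from $j$ commute with $O_\alpha$ and $O_\alpha^*$, so we only need the action on the factor $x_j$.

Label the other orbitals of $\alpha$ by $1,2,3$, and write $O=O_\alpha=c_j^*T$ with $T=\pm c_1^*c_2c_3$. Then $\Omega_\alpha=\eps_j+\eps_1-\eps_2-\eps_3$. Put
\[\chi_+=TT^*=n_1(1-n_2)(1-n_3),\qquad\chi_-=T^*T=(1-n_1)n_2n_3.\]
The anticommutation relations give
\begin{gather*}
[O,c_j]=-T,\qquad[O^*,c_j]=0,\qquad[O^*,[O,c_j]]=(\chi_++\chi_-)c_j,\\
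[O^*,[O,n_j]]=[O,[O^*,n_j]]=n_j\chi_+-(1-n_j)\chi_-.
\end{gather*}
Under $\Pc$, the projections $\chi_\pm$ are replaced by the numbers $g_\pm$. The decay in $u$ follows because $\E'$ produces three Fourier transforms of compactly supported $C^2$ functions.

For $x_j=1$ the result is zero. For $x_j=c_j$ it is $-\gamma(\eps_j)c_j$, by \eqref{gamma}. The case $x_j=c_j^*$ follows by taking adjoints.

For $x_j=n_j-f_j$, the two terms combine into an integral over $u\in\R$. The result is $-\nu_+n_j+\nu_-(1-n_j)$, where $\nu_\pm$ is \eqref{nu} at $\eps_j$ with $g_\pm$ in place of $g_++g_-$. On the surface $\Omega_\alpha=0$ we have $f_jg_+=(1-f_j)g_-$. Hence $\nu_-=f_j\nu(\eps_j)$, and the result is $-\nu(\eps_j)(n_j-f_j)$.
\end{proof}

\subsection{Completing the proof}
A term of $\mathcal I$ vanishes unless each edge meets the union of $S$ and the supports of the edges earlier in time. For a tree, this forces every edge to be branching in the time order. Conversely, every sequence of edges that is branching in this order is a tree.

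We remove the pairs one at a time, starting with the last. Since $\Pc$ commutes with the multiplications, the integrand of $\mathcal I$ has the form
\[\E\,\phi\big(\Pc\,\Cc_{\alpha_k}(u_k)Z\big).\]
Here $\phi$ is a nonrandom linear functional on $\Af_S$ that contains the state and the outer multiplications. The operator $Z$ is built from the first $k-1$ pairs. It belongs to $\Af_Y$, where $Y=Y(\alpha_1,\dots,\alpha_{k-1})$, and depends only on the energies in $Y$.

For each $j\in Y$, there are $D-O(D_1)=D(1+O(\theta))$ edges $\alpha$ as in Lemma \ref{collision}. These edges and their reversals are all the choices for $\alpha_k$. Integrate first in $u_k$, sum over $\alpha_k$, and divide by $D$. By Lemma \ref{collision} and \eqref{PL}, the result is
\[\sum_{j\in S}(1+O(\theta))\,\E\,\phi(\Lc_j\Pc Z).\]
The coefficients $O(\theta)$ depend on neither the energies nor the times. The bound by an integrable function $h$ remains valid when $\av\cdot_0$ is replaced by $\phi\circ\Lc_j\circ\Pc$, since this functional is also bounded and affine in each $f_{j'}$ with $j'\notin S$. So the errors contribute $O(\theta)$ to $\mathcal I$.

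We have thus removed one pair and replaced $\phi$ by $\phi\circ\Lc$. After $k$ steps,
\[\mathcal I=\av{\Mc_p\Lc^{k_p}\cdots\Mc_1\Lc^{k_1}A}_0+O(\theta).\]
This proves Proposition \ref{asym}.\qed

\section{Multiplication on the right}\label{secright}
In this section we prove Proposition \ref{right}. Since $\Uc_t^0$ preserves the hypotheses and multiplies $B$ by a phase, we may take $t=0$. Define $N_B$ by $[\Nc,B]=N_BB$, and put
\[\lambda=e^{(\beta\Omega_B-\mu N_B)/2}\leq C,\qquad R=BG^{1/2}-\lambda G^{1/2}B.\]
We first show that
\begin{equation}\label{R}
\E\|R\|_2^2\leq C\Gamma.
\end{equation}
In the eigenbasis,
\[R_{a'a}=B_{a'a}\big(\sqrt{w_a}-\lambda\sqrt{w_{a'}}\big),\qquad(E_{a'}-E_a-\Omega_B)B_{a'a}=[W,B]_{a'a}.\]
If $B_{a'a}\neq0$, then $\lambda\sqrt{w_{a'}}=\sqrt{w_a}\,e^{-\beta(E_{a'}-E_a-\Omega_B)/2}$. The inequality $|1-e^{-x}|\leq|x|\max(1,e^{-x})$ therefore gives
\[\|R\|_2^2\leq\frac{\beta^2}4\Big(\av{[W,B]^*[W,B]}+\lambda^2\av{[W,B][W,B]^*}\Big).\]
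Only the $O(D)$ edges that meet $S$ contribute to the commutators. Apply \eqref{ibp} with $m=2$. The pair contributes $O(V^2D)$, and the two singletons contribute $O(V^4D^2)$ by Lemma \ref{deriv}. This proves \eqref{R}.

Now write
\[(Z-X)BG^{1/2}=\lambda(Z-X)G^{1/2}B+ZR-XR.\]
In the norm $(\E\|\cdot\|_2^2)^{1/2}$, the first two terms are at most $C\|Z-X\|_{(0)}$ and $C\Gamma^{1/2}$. For the third, $\|XR\|_2^2\leq\|R\|_2\|X^*XR\|_2$, and the definition of $R$ gives
\[\big(\E\|X^*XR\|_2^2\big)^{1/2}\leq\|X^*XB\|_{(0)}+\lambda\|X^*X\|_{(0)}.\]
The right side is bounded by \eqref{norm}, since $X^*XB$ and $X^*X$ are sums of expressions. Cauchy--Schwarz and \eqref{R} yield $\E\|XR\|_2^2\leq C_X\Gamma^{1/2}$. This completes the proof.\qed

\section{Failure at the three-particle level spacing}\label{secsharp}
In this section we prove Theorem \ref{sharp}. Take $S=\{j\}$ and $D_2=1$. Then $D\to\infty$, $\Gamma\to0$ and $\theta$ is bounded. Proposition \ref{remainder} therefore applies, with constants that depend on $\kappa$ but not on $\eps_j$. From now on $\E$ also averages over $\eps_j$.

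The state is the normalized trace. Let $t=\tau/\Gamma$ with $\tau\leq1$, and $I=[0,t]$. Since $\Uc_t^0A=A$, we have $\Phi(J):=\av{A(t)A}=\av{(\Sc(t,0)A)A}$. Expand with $n=4$, and symmetrize in $J\mapsto-J$ to cancel the odd terms. This gives
\begin{equation}\label{symm}
\E\Big|\frac{\Phi(J)+\Phi(-J)}2-\frac14+\Xi\Big|\leq C\tau^2,\qquad\Xi:=-\av{(\Dc_2(I)A)A}.
\end{equation}
Cyclicity of the trace gives $\Xi=\frac12\av{(\Dc_1(I)A)^2}$. For proper edges we have $[O_\alpha,A]=-q_\alpha(j)O_\alpha$ and $\av{O_\alpha^*O_{\alpha'}}=\frac1{16}\mathbf1_{\alpha=\alpha'}$. Hence
\[\Xi=\sum_{\alpha:\,j\in P}\xi_\alpha|J_\alpha|^2,\qquad\xi_\alpha=\frac{V^2}{16}\Big|\int_0^te^{-is\Omega_\alpha}ds\Big|^2.\]
The variables $|J_\alpha|^2$ in this sum are independent standard exponentials.

Let $\Xi'$ be defined with the same energies and an independent copy of the couplings. Given the energies, $\Xi-\Xi'$ is a weighted sum of i.i.d.\ symmetric variables, so its fourth moment is at most $C$ times the square of its variance. By H\"older's inequality, its first absolute moment is at least $c(\sum\xi_\alpha^2)^{1/2}$. Let $\mathsf r$ be the number of edges in the sum with $|\Omega_\alpha|\leq1/t$. Each of them has $\xi_\alpha\geq cV^2t^2$. For any function $z'$ of the energies we obtain
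\begin{equation}\label{anti}
\E|\Xi-z'|\geq\tfrac12\E|\Xi-\Xi'|\geq cV^2t^2\,\E\sqrt{\mathsf r}.
\end{equation}

The density of $\Omega_\alpha$ is continuous, and is positive at zero. So $\E\mathsf r$ is comparable to $D/t$ for large $t$. Two distinct edges in the sum have different charges, both equal to $1$ at $j$. These charges are linearly independent integer vectors, so the two frequencies have a joint density bounded by $\|\rho\|_\infty^2$. Thus $\E\mathsf r^2\leq C(D/t+D^2/t^2)$.

We have $D/t\to\kappa^2/\tau$ and $V^2t^2\to\tau^2/\kappa^2$. For $\tau<\kappa^2$, the Paley--Zygmund inequality gives $\liminf\E\sqrt{\mathsf r}\geq c\kappa\tau^{-1/2}$. Finally, $\Phi(J)$ and $\Phi(-J)$ have the same law given the energies. Combining \eqref{symm} and \eqref{anti}, we get
\[\liminf\E|\Phi(J)-z|\geq c\kappa^{-1}\tau^{3/2}-C\tau^2,\]
which is positive for small $\tau$. Since $\Phi=\sum_aw_a(\psi_a,A(t)A\psi_a)$, this contradicts \eqref{limit}.\qed

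\appendix
\section{Miscellaneous results}\label{app}
For a fixed operator $K$, we regard $\av K$ as a function of independent complex variables $J_\alpha$ and $\eps_j$. We evaluate its derivatives at points where $J_{\bar\alpha}=\overline{J_\alpha}$ and the energies are real.

\begin{lem}\label{deriv}
Any derivative of $\av K$ of total order $n\geq1$, containing $n'$ derivatives in the couplings, is bounded by $3\|K\|V^{n'}(Cn)^n$.
\end{lem}
\begin{proof}
Let $\mathcal H=\beta H-\mu\Nc$. For any operator $Z$, the Duhamel series and H\"older's inequality for Schatten norms give
\[\|e^{-\mathcal H-Z}-e^{-\mathcal H}\|_1\leq(e^{\|Z\|}-1)\tr e^{-\mathcal H}.\]
For $\|Z\|\leq1/3$ the factor in parentheses is below $1/2$. Then $\tr(e^{-\mathcal H-Z}K)/\tr e^{-\mathcal H-Z}$ is holomorphic in $Z$ and bounded by $3\|K\|$. Take $Z=\beta\sum_{l=1}^nz_lZ_l$, where each $Z_l$ is the relevant $O_\alpha$ or $n_j$. Apply Cauchy's estimate on the polydisc $|z_l|\leq(3(1+\beta)n)^{-1}$. A derivative in $J_\alpha$ is $V$ times the corresponding derivative in $z_l$.
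\end{proof}

\begin{lem}\label{decouple}
Let $K\in\Af_Y$, and let $\partial$ be a derivative of order $n\geq0$ in the energies. Then
\[\big|\partial\big(\E_J\av K-\av K_0\big)\big|\leq\Gamma|Y|\,(C(n+2))^{n+2}\|K\|.\]
\end{lem}
\begin{proof}
Multiply the couplings of all edges meeting $Y$ by $\sqrt s$, where $0\leq s\leq1$. At $s=0$, the operator $\beta H-\mu\Nc$ is the sum of its free part on $Y$ and an even element of $\Af_{\Lambda\setminus Y}$. The trace factorizes, so $\av K=\av K_0$. Gaussian integration by parts gives
\[\frac d{ds}\,\E_J\,\partial\av K=\frac12\sum_{\alpha:\,[\alpha]\cap Y\neq\varnothing}\E_J\,\partial_\alpha\partial_{\bar\alpha}\partial\av K,\]
with the derivatives on the right evaluated at the rescaled couplings. The sum has at most $CD|Y|$ terms. Each is at most $3\|K\|V^2(C(n+2))^{n+2}$ by Lemma \ref{deriv}. Integrate in $s$.
\end{proof}

\end{document}
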